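# The Komlós–Major–Tusnády rate under functional dependence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider stationary functions of i.i.d. variables whose dependence decays like $\exp(-ck^\gamma)$, $0<\gamma\le1$. We prove that their partial sums can be approximated by Brownian motion with almost sure error $O((\log n)^{1/\gamma})$ if and only if they satisfy a large deviation bound. This proves the conjecture of Cuny, Dedecker, Korepanov and Merlevède that the optimal rate $O(\log n)$ holds for Hölder observables of the doubling map and of Young towers with exponential tails. It also gives the rate $O(\log n)$ for random matrix products with an exponential moment.

## 1. Results

Let $(\varepsilon_t)_{t\in\mathbb Z}$ be i.i.d. in a standard Borel space, and let $X_t=g((\varepsilon_{t+u})_{u\in\mathbb Z})$ be real, integrable and centred. For an integer interval $I$ write
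$$\mathcal F_I=\sigma(\varepsilon_t:t\in I),\qquad E_I=E[\,\cdot\mid\mathcal F_I],\qquad S_I=\sum_{t\in I}X_t,\qquad S_n=S_{(0,n]}.$$
Put $\omega(k)=\|X_0-E_{[-k,k]}X_0\|_1$. This is at most the tail sum of Wu's $L^1$ functional dependence coefficients.

The *almost sure invariance principle (ASIP) with rate $r_n$* holds if some extension of the probability space carries a standard Brownian motion $W$ such that $S_n=\sigma W_n+O(r_n)$ a.s., for a constant $\sigma\ge0$.

**Theorem 1.** Let $0<\gamma\le1$ and assume
$$\omega(k)\le Ce^{-ck^\gamma}.\tag{D}$$
The ASIP with rate $(\log n)^{1/\gamma}$ holds if and only if, for some $A,C,c>0$,
$$P(|S_k|>x)\le Ce^{-cx^\gamma}\qquad(k\ge1,\ x\ge Ak).\tag{L}$$
In that case we may take $\sigma^2=\lim ES_n^2/n$, and for every $n\ge2$ there is a coupling with
$$P\Big(\max_{k\le n}|S_k-\sigma W_k|>C(\log n)^{1/\gamma}\Big)\le C/n.\tag{1}$$

Condition (L) is automatic for bounded variables.

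**Corollary 2.**

**(a)** Suppose $\omega(k)\le Ce^{-ck^{\gamma_1}}$ and $P(|X_0|>x)\le Ce^{-cx^{\gamma_2}}$, where $0<\gamma_1<\infty$ and $0<\gamma_2\le\infty$ ($\gamma_2=\infty$ means bounded). Then the ASIP holds with rate $(\log n)^{\max(1,\,1/\gamma_1+1/\gamma_2)}$. For every $(\gamma_1,\gamma_2)$ this rate is optimal in the class.

**(b)** Let $f$ be nonuniformly expanding [CDKM1, §2.1] or nonuniformly hyperbolic [CDKM2, §2.1], with return time tails $O(e^{-cn^\gamma})$, $0<\gamma\le1$. Then Birkhoff sums of centred real Hölder observables satisfy the ASIP with rate $(\log n)^{1/\gamma}$. For $\gamma=1$ this is optimal for every observable with $\sigma>0$.

**(c)** Let $A_n=\varepsilon_n\cdots\varepsilon_1$, where the $\varepsilon_t$ have a strongly irreducible and proximal law on $GL_d(\mathbb R)$ with top Lyapunov exponent $\lambda$. Put $N(g)=\max(\|g\|,\|g^{-1}\|)$, and suppose $E\exp(c(\log N(\varepsilon_0))^\gamma)<\infty$ with $0<\gamma\le1$. Then $\log\|A_n\|-n\lambda$ and $\log|A_nx|-n\lambda$, for $x\ne0$, satisfy the ASIP with rate $(\log n)^{1/\gamma}$.

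The case $\gamma=1$ of (b) includes the doubling map, Axiom A attractors, dispersing billiards and Benedicks–Carleson Hénon maps.

### Previous results

Komlós, Major and Tusnády [KMT] proved the rate $\log n$ for i.i.d. variables with an exponential moment. Merlevède and Rio [MR] obtained it for bounded functions of geometrically ergodic Markov chains. Their regeneration argument does not cover general Hölder observables of the doubling map. Berkes, Liu and Wu [BLW] obtained $o(n^{1/p})$ under functional dependence, and Korepanov [Ko] transferred this to Young towers.

To my knowledge, the best previous exponents of $\log n$ are the following.

| Setting | Previous exponent | This paper |
|---|---|---|
| Doubling map, exponential towers | $2$ [CDKM1] | $1$ |
| Stretched exponential expanding towers | $1+1/\gamma$ [CDKM1] | $1/\gamma$ |
| Setting (a) | $1+1/\gamma_1+1/\gamma_2$ [CDM] | $\max(1,1/\gamma_1+1/\gamma_2)$ |
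| Matrix products | $1+2/\gamma$; $2$ for compact support [CDM] | $1/\gamma$; $1$ |

The exponent $1$ in the first row is conjectured in [CDKM1, Remark 1.7]. The rates of [CDM] are still those used in the recent paper [BM]. Jirak [Ji] obtains sharp couplings of the single sum $S_n$, rather than of the path. An $O(\log n)$ formula appears inside a proof in [Th], but the theorem stated there has error $O(n^{1/2-\delta})$.

### Method

In the setting of Corollary 2(a), condition (L) is a bound of the kind given by the Bernstein inequality of Xu, Wang, Zhao and Yu [XWZY, Theorem 4], which adapts [MPR] to functional dependence. Their proof truncates at a level adapted to each scale, and bounds by telescoping the error made in factorising a Laplace transform.

We arrange similar factorisation errors in an exact renewal equation. This shows that the Laplace transform has no zeros in a complex disc (§4). For $m$-dependent variables, expansions of this kind go back to Heinrich [He].

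We also prove that, for independent blocks, the coupling error is governed by the radius of this disc and not by the size of the blocks (§3). Finally we use the two-stage conditioning of [BLW], with block boundaries chosen by stopping times (§5).

## 2. Conventions and quoted tools

Constants $C,c>0$ may change from line to line. They never depend on $n$, on the block length, or on values being conditioned upon. The symbol $\mathsf e(j)$ denotes a bound of the form $Ce^{-cj^\gamma}$. It absorbs polynomial factors, positive powers and tail sums. To *clip* a variable at $b$ means to project it onto $[-b,b]$.

Two random sequences of length at most $n$ are **$r$-close** if, in some coupling, all their partial sums differ by at most $r$ outside an event of probability $C/n$. We use the same word for the partial sum processes.

Couplings are composed by the gluing lemma. Conditional couplings can be chosen measurably at the price of doubling $r$: apply [Vi, Corollary 5.22] to the cost $\min(1,(d/r-1)_+)$, where $d$ is the maximal difference.

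We use two known theorems.

**Sakhanenko's theorem [Sa].** Let $\xi_i$ be independent and centred, and suppose that for some $a>0$
$$aE|\xi_i|^3e^{a|\xi_i|}\le E\xi_i^2.\tag{2}$$
Then they can be coupled with independent $G_i\sim N(0,E\xi_i^2)$ so that, with $c$ absolute,
$$E\exp\Big(ca\max_k\Big|\sum_{i\le k}(\xi_i-G_i)\Big|\Big)\le1+a\Big(\sum_iE\xi_i^2\Big)^{1/2}.$$

**Superposition principle [AGS, Theorem 8.2.1].** Suppose a weakly continuous curve $(\mu_\alpha)$ of laws on $\mathbb R^N$ solves $\partial_\alpha\mu_\alpha+\operatorname{div}(b_\alpha\mu_\alpha)=0$, with $\iint|b_\alpha|^2d\mu_\alpha\, d\alpha<\infty$. Then there is a random absolutely continuous curve $\Xi$ with $\Xi_\alpha\sim\mu_\alpha$ and $\dot\Xi_\alpha=b_\alpha(\Xi_\alpha)$ for almost every $\alpha$.

## 3. Independent variables with zero-free Laplace transforms

**Theorem 3.** Let $\xi_1,\dots,\xi_N$, $N\le n$, be independent and centred, with variances $v_i\le A\tau^2\log n$. Suppose
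$$0<|Ee^{z\xi_i}|\le\exp(Av_i/\tau^2)\qquad(z\in\mathbb C,\ |z|\le1/\tau).$$
Then $(\xi_i)$ is $C\tau\log n$-close to independent $N(0,v_i)$ variables, with constants depending only on $A$.

The hypothesis is essentially membership in Zaitsev's class $\mathcal A_1(C\tau)$ [Za]. The point is that $v_i$ may be much larger than $\tau^2$. Götze and Zaitsev [GZ] treat that regime under smoothness assumptions, which are unavailable here.

### 3.1. Variables with Stein kernels

A *Stein kernel* of $Y$ is a function $\kappa$ with $E(Y-EY)f(Y)=E\kappa(Y)f'(Y)$ for smooth $f$. Stein's method was introduced into strong approximation by Chatterjee [Ch]. The next proof combines the interpolation of Ledoux, Nourdin and Peccati [LNP] with a dyadic paraproduct.

**Lemma 4.** Let $Y_1,\dots,Y_N$, $N\le n$, be independent, centred and bounded, with variances $v_i\ge cs^2$ and bounded Stein kernels $\kappa_i$. Suppose $a_i=\kappa_i(Y_i)-v_i$ satisfies $Ee^{ta_i}\le e^{Cs^2t^2}$ for real $t$. Then $(Y_i)$ is $C\log n$-close to independent $G_i\sim N(0,v_i)$.

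*Proof.* By adding independent copies, assume $N=2^J\le2n$. Let $P_j$ be the matrix that averages over dyadic blocks of length $2^j$, and let $P_{J+1}=0$. Set $\mathsf A=\operatorname{diag}(a_i)$ and
$$D=\sum_{j=0}^J(P_j+P_{j+1})\,\mathsf A\,(P_j-P_{j+1}).$$
Telescoping gives $D+D^\top=2\mathsf A$.

Take $G$ independent of $Y$. Put $\hat G_i=G_i/v_i$ and $Y^\alpha=Y\cos\alpha+G\sin\alpha$ for $0\le\alpha\le\pi/2$. For $f\in C_c^\infty(\mathbb R^N)$,
$$\frac d{d\alpha}Ef(Y^\alpha)=-\sin\alpha\cos\alpha\,E\sum_ia_i\partial_{ii}f(Y^\alpha)=-\cos\alpha\,E\langle D^\top\hat G,\nabla f(Y^\alpha)\rangle.$$
The first equality is the Stein identity. The second uses $\sum_ia_i\partial_{ii}f=\sum_{i,l}D_{il}\partial_{il}f$ and Gaussian integration by parts given $Y$.

So the laws of $Y^\alpha$ solve the continuity equation with $b_\alpha(x)=-\cos\alpha\,E[D^\top\hat G\mid Y^\alpha=x]$. The superposition principle gives a coupling $(\Xi_0,\Xi_{\pi/2})$ of $Y$ and $G$. By Minkowski's and Jensen's inequalities, for all $u\in\mathbb R^N$ and $p\ge2$,
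$$\|\langle u,\Xi_0-\Xi_{\pi/2}\rangle\|_p\le\|\langle Du,\hat G\rangle\|_p\le C\sqrt p\,s^{-1}\big\||Du|_2\big\|_p.\tag{3}$$

Take $u=1_{[1,k]}$. Let $I_j$ be the dyadic block of length $2^j$ containing $k$, and let $I_{J+1}=I_J$. The vector $(P_j-P_{j+1})u$ is supported in $I_{j+1}$, bounded by $1$, and constant on blocks of length $2^j$.

Let $\mathcal D_j$ consist of the at most two such blocks inside $I_{j+1}$. Put $e_I=|I|^{-1/2}1_I$ and $\beta_j^2=\sum_{I\in\mathcal D_j}\langle a,e_I\rangle^2$. Coordinatewise, $|Du|\le2\sum_j\beta_j2^{-j/2}1_{I_{j+1}}$. Hence
$$|Du|_2^2\le8\sum_{j,l}\beta_j\beta_l2^{-|j-l|/2}\le C\sum_j\beta_j^2.$$

The Gram matrix of these at most $2J+2$ vectors $e_I$ has bounded row sums. With independent standard normals $g_I$ and $\lambda=c/s$ for a small $c$, it follows that
$$Ee^{\lambda^2\sum\beta_j^2/2}=Ee^{\lambda\langle a,\sum g_Ie_I\rangle}\le Ee^{C\lambda^2s^2\sum g_I^2}\le2^{2J+2}.$$
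Thus (3) is at most $C\sqrt{p(p+J)}$. Take $p=2+\log n$, and use Markov's inequality and a union bound over $k$. ∎

### 3.2. Smoothing

Call a centred variable *normalised* if its log-Laplace transform $\Lambda$ is analytic on $|z|\le2$ and satisfies $|\Lambda'''|\le\Lambda''(0)/4$ there. Independent sums of normalised variables are normalised.

**Lemma 5.** Let $\mu$ be the law of a sum of two independent normalised variables. Suppose $\mu$ has variance $s^2\ge s_0^2$, and each summand has variance at least $s^2/3$. There are laws $\tilde\mu,\tilde\nu,\nu$ with the following properties, where $s_0$ and all constants are absolute.

1. $\int(1+x^2)\,d(|\mu-\tilde\mu|+|\nu-\tilde\nu|)\le Ce^{-cs^2}$.
2. $\tilde\mu=\int\mu_\lambda\,\Pi(d\lambda)$ and $\tilde\nu=\int\nu_\lambda\,\Pi(d\lambda)$ for a law $\Pi$. The laws $\mu_\lambda,\nu_\lambda$ have equal means and equal variances, at most $C$. After centring, both satisfy (2) with $a=c$.
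3. $\nu$ has compact support and a bounded Stein kernel $\kappa$, with $\int e^{t(\kappa-\operatorname{Var}\nu)}d\nu\le e^{Cs^2t^2}$ for real $t$.

*Proof.* Let $\varphi=e^\Lambda$ be the Laplace transform of $\mu$. Define the real functions
$$p(x)=\frac1{2\pi}\int_{|t|\le1}\varphi(it)e^{-itx}dt,\qquad q(x)=\frac1{2\pi}\int_{|t|>1}\frac{\varphi(it)}{(-it)^3}e^{-itx}dt.$$
Then $q\in C^1$, and $q'''=\mu-p$ as distributions.

*Estimates for $p$.* On $|z|\le2$ we have $|\Lambda''-s^2|\le s^2/2$. Hence
$$|\varphi(u+it)|\le\varphi(u)e^{-s^2t^2/4}\qquad(|u|,|t|\le1).$$
For $|x|\le s^2/4$, solve $\Lambda'(\theta)=x$ and put $I=\theta x-\Lambda(\theta)$. Taylor's formula gives
$$|\theta|\le\frac{2|x|}{s^2},\qquad\Big|\theta-\frac x{s^2}\Big|\le\frac{x^2}{2s^4},\qquad\frac{x^2}{3s^2}\le I\le\frac{x^2}{s^2}\le\frac{s^2}{16}.$$

Move the contours defining $p,p',q,q'$ to $\operatorname{Re}z=\theta$. For $u$ between $0$ and $\theta$ we have $\Lambda(u)\le ux$. So the horizontal segments at $\operatorname{Im}z=\pm1$ contribute $O(e^{-s^2/4})=O(s^{-3}e^{-I})$.

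For $|t|\le1$,
$$\varphi(\theta+it)e^{-(\theta+it)x}=e^{-I}\Big(e^{-\Lambda''(\theta)t^2/2}+O(s^2|t|^3e^{-s^2t^2/4})\Big).$$
Integrating this against $1$ and against $t$ gives $p\asymp e^{-I}/s$ and $p'+\theta p=O(s^{-3}e^{-I})$. Therefore, on $|x|\le s^2/4$,
$$0<p(x)\le\frac Cse^{-x^2/(3s^2)},\qquad\frac{p'(x)}{p(x)}=-\frac x{s^2}+r(x),\qquad|r(x)|\le\frac C{s^2}+\frac{x^2}{2s^4}.\tag{4}$$

*Estimates for $q$.* We have $\varphi(\theta+it)/\varphi(\theta)=f_1(t)f_2(t)$, where the $f_l$ are characteristic functions with $|f_l(t)|\le e^{-s^2t^2/12}$ on $[-1,1]$. The function $|f_l|^2$ is positive definite, and $(1-|t|)_+$ has a nonnegative Fourier transform. So for every $t_0$,
$$\int(1-|t|)_+|f_l(t_0+t)|^2dt\le\int(1-|t|)_+|f_l(t)|^2dt\le C/s.$$
By Cauchy–Schwarz, $|f_1f_2|$ has integral at most $C/s$ over every unit interval. The shifted contour integrals therefore give $|q|+|q'|\le Cp$.

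Since $q'''\ge-p$, the right-continuous version of $q''$ satisfies
$$q'(x)-q'(x-1)-Cp(x)\le q''(x)\le q'(x+1)-q'(x)+Cp(x).$$
Using also $\mu=p+q'''$, we obtain
$$|q(x)|+|q'(x)|+|q''(x)|+\mu(x,x+1]\le Cp(x)\qquad(|x|\le s^2/5).\tag{5}$$

*The mixtures.* We choose $K$ large, then $\delta\le1/6$ small, then $s_0$ large. Put $R=\delta s^2$ and $p_0=p1_{[-R,R]}$. By (4) we may assume $|p'/p|\le1/(2K)$ on $[-R,R]$.

Let $\chi_\lambda(x)=(\pi K)^{-1}\operatorname{sech}((x-\lambda)/K)$, so that $\int\chi_\lambda\, d\lambda=1$. Take a smooth $0\le\psi\le1$, supported in $(-R,R)$ and equal to $1$ on $[-R/2,R/2]$, whose first three derivatives are bounded by $1/K$. Define
$$\rho_\lambda=\chi_\lambda\big(\psi\mu+(1-\psi)p_0\big),\qquad\rho^*_\lambda=\rho_\lambda-(\chi_\lambda\psi q)'''.$$
These measures have the same moments of orders $0,1,2$. By Leibniz's rule, $\rho_\lambda^*$ has density
$$\chi_\lambda p_0-3(\chi_\lambda\psi)'q''-3(\chi_\lambda\psi)''q'-(\chi_\lambda\psi)'''q.$$
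The three derivatives of $\chi_\lambda\psi$ are bounded by $C\chi_\lambda/K$. By (5), for large $K$ this density lies between $\frac12\chi_\lambda p_0$ and $\frac32\chi_\lambda p_0$.

Let $\mu_\lambda,\nu_\lambda,\nu$ be $\rho_\lambda,\rho_\lambda^*,p_0$ divided by their masses, and let $\Pi(d\lambda)\propto\rho_\lambda(\mathbb R)\,d\lambda$. Let $\bar\lambda$ be the point of $[-R,R]$ nearest to $\lambda$. On $[-R,R]$,
$$ce^{-3|x-\bar\lambda|/(2K)}\le\frac{\chi_\lambda(x)p(x)}{\chi_\lambda(\bar\lambda)p(\bar\lambda)}\le Ce^{-|x-\bar\lambda|/(2K)}.$$
With (5), this shows that $\mu_\lambda$ and $\nu_\lambda$ have uniform exponential tails about $\bar\lambda$. Also $\nu_\lambda$ has a uniformly bounded density, so the common variance is bounded below. This proves 2.

Next,
$$\int\rho_\lambda\,d\lambda-\mu=(1-\psi)(p_0-\mu),\qquad\int\rho_\lambda^*\,d\lambda-p_0=-3\psi'q''-3\psi''q'-\psi'''q.$$
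Both are supported on $|x|\ge R/2$. Chernoff's bound, (4) and (5) give 1. In particular $\nu$ has mean $b=O(e^{-cs^2})$ and variance $s^2+O(e^{-cs^2})$.

*The Stein kernel.* It is
$$\kappa(x)=\frac1{p(x)}\int_x^R(y-b)p(y)\,dy=-\frac1{p(x)}\int_{-R}^x(y-b)p(y)\,dy.$$
For $0\le x\le y\le R$, (4) gives $p(y)/p(x)\le Ce^{-(y^2-x^2)/(4s^2)}$, and
$$\kappa(x)-s^2=-s^2\frac{p(R)}{p(x)}+\int_x^R(s^2r(y)-b)\frac{p(y)}{p(x)}\,dy.$$
The first term is $O(1)$ for $x\le R/2$, and $O(s^2)=O(x)$ otherwise. The second is bounded by
$$C\int_x^\infty(1+y^2/s^2)e^{-(y^2-x^2)/(4s^2)}dy\le C(s+x).$$
Negative $x$ is symmetric, so $|\kappa(x)-s^2|\le C(s+|x|)$. Together with (4) and $\int\kappa\,d\nu=\operatorname{Var}\nu$, this proves 3. ∎

### 3.3. Proof of Theorem 3

The Borel–Carathéodory and Cauchy inequalities give $|\Lambda_i'''|\le CA\tau v_i$ on $|z|\le1/(4\tau)$. After dividing by $C_A\tau$, we may assume that the $\xi_i$ are normalised and $v_i\le\log n$.

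Form consecutive groups with variances in $[M\log n,2M\log n]$, and pair consecutive groups into blocks. A final remainder of variance at most $3M\log n$ is left over. Take the absolute constant $M$ so large that Lemma 5 applies to every block sum, with $e^{-cs^2}\le n^{-2}$.

By Doob's exponential inequality, all partial sums inside blocks and inside the remainder are at most $C\log n$ in modulus, outside probability $C/n$. The same holds for the Gaussian sequence. So it suffices to couple the block sums.

We change their laws along $\mu\to\tilde\mu\to\tilde\nu\to\nu\to$ Gaussian.

- The first and third changes have total variation cost $C/n$ in all.
- For the second, draw the labels $\lambda$ independently for the blocks. Given the labels, Sakhanenko's theorem makes both sequences $C\log n$-close to the same Gaussian sequence.
- The fourth is Lemma 4, after centring.

Restoring the exact means and variances costs $C/n$ in $L^1$. ∎

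## 4. A zero-free disc under dependence

Let $H(I)$ be complex $\mathcal F_I$-measurable variables, indexed by the subintervals of a finite interval $Q$, with $H(\emptyset)=0$. Their *interactions* are
$$\Phi(a,b]=H(a,b]-H(a+1,b]-H(a,b-1]+H(a+1,b-1].$$
Then $H(I)=\sum_{J\subset I}\Phi(J)$, where the sum is over nonempty intervals.

Call $Y$ **regular on $Q$** if $Y=H(Q)$ for a family satisfying
$$|H(I)|\le C|I|,\qquad\|\Phi(J)\|_1\le\mathsf e(|J|).\tag{6}$$
Since $|\Phi(J)|\le C|J|$, we then also have $\|\Phi(J)\|_2\le\mathsf e(|J|)$. Regularity is preserved by centring, by bounded linear combinations, and by enlarging $Q$ (use $H(I\cap Q)$). No stationarity is assumed.

**Lemma 6.** If $Y$ is centred and regular on an interval of length $k$, then
$$0<|Ee^{zY}|\le e^{Ck|z|^2}\qquad(|z|\le ck^{\gamma-1}).$$

*Proof.* Let $Q=(0,k]$ and centre every $H(I)$. For $r<s<t$ set
$$f(r,s,t)=e^{z(H(r,t]-H(s,t])}-e^{z(H(r,t-1]-H(s,t-1])}.$$
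Telescoping gives
$$e^{zH(r,k]}=\Big(e^{zH(r,s]}+\sum_{t=s+1}^kf(r,s,t)\Big)e^{zH(s,k]}.$$
Start with $(r,s)=(a,a+1)$. In the term containing $f(r,s,t)$, expand $e^{zH(s,k]}$ by the same identity with the pair $(s,t)$, and continue. By independence, $Z_a=Ee^{zH(a,k]}$ satisfies
$$Z_a=\sum_{j=1}^{k-a}w_{a,j}Z_{a+j},\qquad w_{a,j}=\sum E\Big[e^{zH(t_{l-1},t_l]}\prod_{i=2}^lf(t_{i-2},t_{i-1},t_i)\Big].\tag{7}$$
The last sum is over $l\ge1$ and $a=t_0<a+1=t_1<\dots<t_l=a+j$.

The two exponents in $f(t_{i-2},t_{i-1},t_i)$ differ by $z\Delta_i$, where
$$\Delta_i=\sum_{t_{i-2}\le u<t_{i-1}}\Phi(u,t_i],\qquad\|\Delta_i\|_2\le Ce^{-2c(t_i-t_{i-1})^\gamma}.$$
Hence this factor is at most $|z\Delta_i|e^{C|z|(t_i-t_{i-2})}$ in modulus.

The $\Delta_i$ with even index are independent, and so are those with odd index. Cauchy–Schwarz gives $E\prod|\Delta_i|\le\prod\|\Delta_i\|_2$. By subadditivity of $x^\gamma$, for $j\ge2$,
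$$|w_{a,j}|\le e^{C|z|j-c(j-1)^\gamma}\sum_{l\ge2}\Big(C|z|\sum_{d\ge1}e^{-cd^\gamma}\Big)^{l-1}.$$
The series is bounded for $|z|\le z_0$, a small constant.

Every $Ee^{zH(I)}$ equals $1+O(z^2)$, and $w_{a,j}$ does not depend on $k$. Using (7) with $k$ replaced by $a+j$, induction on $j$ shows that $w_{a,j}-1_{j=1}$ vanishes to second order at $0$. Schwarz's lemma on $|z|\le z_0/j$, and the preceding bound outside that disc, give
$$|w_{a,j}-1_{j=1}|\le C_1j^2|z|^2e^{C_1|z|j-c_1j^\gamma}\qquad(|z|\le z_0).$$

Put $C_2=C_1\sum_jj^2e^{-c_1j^\gamma/2}$. Restrict $z$ so that $|z|\le\min(1,z_0,1/(2C_2))$ and $(C_1+1)|z|\le c_1k^{\gamma-1}/2$. We show by downward induction from $Z_k=1$ that
$$|Z_a/Z_{a+1}-1|\le C_2|z|^2\le|z|/2.$$
The induction hypothesis gives $|Z_{a+j}/Z_{a+1}|\le e^{|z|j}$. For $j\le k$ we have $(C_1+1)|z|j\le c_1j^\gamma/2$. Dividing (7) by $Z_{a+1}$ now closes the induction. Multiplying the ratios proves the lemma. ∎

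We need a criterion for regularity. Let $Q=(u,v]$ with $m\le|Q|\le6m$, let $u\le t\le v$, and put $Q_j=Q\cap(t-2j,t+2j]$. Call an $\mathcal F_Q$-measurable $U$ **localised at $t$** if $|U|\le Cm$ and, for $1\le j<m$, there is an $\mathcal F_{Q_j}$-measurable $U_j$ with
$$|U_j|\le Cj,\qquad E\min(1,|U-U_j|)\le\mathsf e(j).$$

**Lemma 7.** A localised variable is regular.

*Proof.* Set $U_0=0$, $U_m=U$ and $Q_m=Q$. Then $j\le|Q_j|\le6j$ and $\|U_j-U_{j-1}\|_1\le\mathsf e(j)$. Define $\Phi(J)=\sum_{j:Q_j=J}(U_j-U_{j-1})$. Then $H(I)=U_j$ for the largest $j$ with $Q_j\subset I$, or $0$ if there is none. This gives (6). ∎

## 5. Proof of Theorem 1

Assume (D) and (L) in §§5.1–5.4.

### 5.1. Truncation at every scale

Let $\bar S_I$ be $S_I$ clipped at $A|I|$. By (L), $\|S_I-\bar S_I\|_1\le\mathsf e(|I|)$. From now on
$$H(I)=E_I\bar S_I-E\bar S_I,$$
and $\Phi$ denotes the interactions of this family. It is stationary and centred, and $|H(I)|\le2A|I|$.

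We check the second part of (6). Up to an error $\mathsf e(|J|)$, we may replace $H(I)$ by $E_IS_I$. For $J=[a,b]$ with $a<b$, and $t$ in its left half, the contribution of $X_t$ to the interaction is then
$$(E_{[a,b]}-E_{[a,b-1]})X_t-1_{t>a}(E_{[a+1,b]}-E_{[a+1,b-1]})X_t.$$
Both operators annihilate variables that do not involve $\varepsilon_b$. So this has $L^1$ norm at most $4\omega(b-t-1)$. The right half is symmetric, and (6) follows.

Next, uniformly in $I$ and $j\ge1$,
$$P(|S_I-H(I)|>Cj)\le\mathsf e(j).\tag{8}$$
For $2j>|I|$ this follows from (L). Otherwise let $I',I''$ be the first and last $j$ points of $I$. By (D) and (L), $S_I-H(I)$ is within $\mathsf e(j)$ in $L^1$ of $(1-E_I)(\bar S_{I'}+\bar S_{I''})$, which is bounded by $4Aj$. This proves (8).

By (L), $X_0\in L^4$. Interpolation upgrades (D) to $L^2$, so $|EX_0X_k|\le\mathsf e(k)$. Thus, for some $\sigma\ge0$,
$$ES_k^2=\sigma^2k+O(1),\qquad\|H(I)\|_2=\sigma|I|^{1/2}+O(1).\tag{9}$$

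### 5.2. Proof of (1) when $\sigma>0$

We may assume $n$ is large. Let $m=\lceil(K_1\log n)^{1/\gamma}\rceil$, with $K_1$ so large that each of the finitely many bounds $\mathsf e(m)$ below is at most $Cn^{-2}$. Let $N=\lceil n/(6m)\rceil$.

We will apply Theorem 3 twice, with $\tau=Cm^{1-\gamma}$ and variances of order $m$. This is permitted because $m\le C\tau^2\log n$. The resulting error is $C\tau\log n\le Cm$.

**Step 1: blocks.** Put
$$B_t=H(t-m,t+m]-H(t-m,t]-H(t,t+m].$$
This is the sum of $\Phi(J)$ over $J\subset(t-m,t+m]$ containing $t$ and $t+1$. So $\|B_t\|_2\le C$. Replacing $m$ by $j$ gives approximants showing that $B_t$ is localised at $t$.

Let $\xi_1=H(0,3m]+B_{3m}+H(3m,6m]$, and let $\xi_i$ be its translate to the cell $(6m(i-1),6mi]$. Set
$$T_k=\sum_{i\le k}\xi_i+\sum_{i<k}B_{6mi}.$$
Then $H(0,6mk]-T_k$ is a sum of distinct $\Phi(J)$ with $J\subset(0,6mk]$ and $|J|>m$. By (6) and (8), $(T_k)_{k\le N}$ is $Cm$-close to $(S_{6mk})_{k\le N}$.

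Interactions of disjoint intervals are independent and centred. Summing separately over each length $|J|$, we also get, for all $k$,
$$\|S_{6mk}-T_k\|_2\le C+\sqrt k\,\mathsf e(m).\tag{10}$$

**Step 2: good boundaries.** Fix $c_0>0$ with $E\Phi(J)^2\le Ce^{-4c_0|J|^\gamma}$. For $m\le t\le2m$ and $1\le\ell\le t$, let $\mathcal E(t,\ell)\in\mathcal F_{(t-\ell,t]}$ be the event that
$$E_{(t-\ell,t]}[\Phi(J)^2]>Ke^{-c_0|J|^\gamma}\quad\text{for some }J=(t-\ell,r],\ r>t.$$
Markov's inequality gives $P(\mathcal E(t,\ell))\le(C/K)e^{-2c_0\ell^\gamma}$. Call $t$ *good* if none of these events occurs.

Suppose that none of $m,\dots,m+j$ is good, where $j\le m$. Start at $m+j$ and repeatedly jump from $t$ to $t-\ell$, where $\mathcal E(t,\ell)$ occurs, until falling below $m$. The events used concern disjoint intervals of total length greater than $j$. For large $K$, independence gives
$$P(\text{no good site in }[m,m+j])\le e^{-c_0j^\gamma}\sum_{r\ge1}\Big(\frac CK\sum_{\ell\ge1}e^{-c_0\ell^\gamma}\Big)^r\le e^{-c_0j^\gamma}.\tag{11}$$

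Let $a$ be the first good site. If there is none, set $a=2m$ and declare a *failure*. Then $\{a=t\}\in\mathcal F_{(0,t]}$. Define $b\in[4m,5m]$ by the mirror construction, starting from $6m$.

Reveal $a$, $b$ and the innovations in $(0,a]\cup(b,6m]$, and do the same in every cell. Call the resulting $\sigma$-field $\mathcal R$. Given $\mathcal R$, the hidden innovations are i.i.d. with their original law, the $\xi_i$ are independent, and all $B_{6mi}$ are known. The probability of any failure in the first $N$ cells is at most $C/n$.

**Step 3: the first Gaussian replacement.** Condition on $\mathcal R$, with no failure. The term
$$H(0,3m]-H(0,a]-H(a,3m]$$
is a sum of interactions containing $a$ and $a+1$. Since $a$ is good, its conditional $L^2$ norm is bounded. It is also localised at $a$ on $(a,b]$ under the conditional law, with approximants $H(a-j,a+j]-H(a-j,a]-H(a,a+j]$. The same holds at $b$.

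Hence $\xi_1$ is a constant, plus $H(a,3m]+H(3m,b]$, plus three localised terms of bounded $L^2$ norm. After centring it is regular on $(a,b]$, uniformly in the revealed values. By (9) its conditional variance is of order $m$. Lemma 6 and Theorem 3 therefore apply conditionally.

The conditional mean and variance split as $M^L+M^R$ and $V^L+V^R$, where
$$M^L=E[H(0,3m]\mid\mathcal R],\qquad V^L=\operatorname{Var}(H(0,3m]+B_{3m}\mid\mathcal R)-\tfrac12EB_{3m}^2,$$
and $M^R,V^R$ are defined with $H(3m,6m]$. Indeed, the two halves are conditionally independent, and $B_{3m}$ is independent of $\mathcal R$.

Both $M^L$ and $V^L$ are $\mathcal F_{(0,2m]}$-measurable. On a left failure, redefine $V^L$ to be
$$v^L=\operatorname{Var}(H(m,3m]+B_{3m})-\tfrac12EB_{3m}^2,$$
and proceed similarly on the right. By (9) and the bounds above, $V^L$ and $V^R$ then always lie between $cm$ and $Cm$.

Let $G_i^L,G_i^R$ be independent standard normals, independent of the innovations. Put $\eta_i^L=M_i^L+(V_i^L)^{1/2}G_i^L$, and define $\eta_i^R$ likewise. We have shown that $(T_k)_{k\le N}$ is $Cm$-close to
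$$T_k'=\sum_{i\le k}(\eta_i^L+\eta_i^R)+\sum_{i<k}B_{6mi}.$$

**Step 4: the conditional moments are regular.** We show that $M^L-H(0,m]$ and $V^L-v^L$ are localised at $m$ on $Q=(0,3m]$. Both are bounded by $Cm$. Fix $1\le j<m$.

Let $a_j$ be the first $t\in[m,m+j]$ at which no $\mathcal E(t,\ell)$ with $\ell\le j$ occurs, or $m$ if there is none. It is $\mathcal F_{Q_j}$-measurable. By (11) and a union bound over $\ell>j$,
$$P(a\ne a_j\text{ or left failure})\le\mathsf e(j).\tag{12}$$

*The mean.* On $\{a=t\}$,
$$M^L-H(0,m]=E_{(0,t]}\big[H(0,3m]-H(0,m]-H(t,3m]\big].$$
The bracket is a sum of interactions meeting $[m,t]$. For $t\le m+j$, intersect its three intervals with $Q_j$. The resulting conditional expectation is $\mathcal F_{Q_j}$-measurable and bounded by $Cj$. Only interactions of length greater than $j$ are omitted, so the $L^1$ error is $\mathsf e(j)$. Substitute $t=a_j$, sum the errors over $t$, and use (12). This gives the required approximant.

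*The variance.* Expand $H(0,3m]+B_{3m}$ into interactions. On $\{a=t\}$, without failure, $V^L-v^L=\sum_{J,J'}\Gamma_t(J,J')$, where
$$\Gamma_t(J,J')=\operatorname{Cov}(\Phi(J),\Phi(J')\mid\mathcal F_{(0,t]})-1_{J\cup J'\subset(m,\infty)}\operatorname{Cov}(\Phi(J),\Phi(J')).$$
This variable is $\mathcal F_{J\cup J'}$-measurable, and its $L^1$ norm is at most $\mathsf e(|J|)\mathsf e(|J'|)$. It vanishes unless $J\cap J'\ne\emptyset$ and $J\cup J'$ meets $[m,t]$. For given lengths $\ell,\ell'$ there are at most $(\ell+\ell')^2(t-m+1)$ such pairs.

If $t$ is good, every $\Phi(J)$ has conditional variance at most $\mathsf e(|J|)$. This variance is zero when $J$ lies to the left of the cut at $t$, is the unconditional one when $J$ lies to the right, and is controlled by goodness otherwise. Consequently
$$|V^L-v^L|\le C(a-m+1).$$

As approximant take $\sum_{J\cup J'\subset Q_j}\Gamma_{a_j}(J,J')$, clipped at $C(j+1)$. Outside the event in (12), clipping does not increase the error. The omitted nonzero pairs have $|J\cup J'|>j$, so they contribute $\mathsf e(j)$ in $L^1$. This proves the claim.

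By Lemma 7, $M^L$ and $V^L-v^L$ are regular. So are their mirror images.

**Step 5: the second Gaussian replacement.** Regroup $T'$ around the revealed intervals by setting
$$\zeta_i=\eta_i^R+B_{6mi}+\eta_{i+1}^L.$$
The $\zeta_i$ are centred and i.i.d., and
$$T_k'-\sum_{i\le k}\zeta_i=\eta_1^L-B_{6mk}-\eta_{k+1}^L.$$
The right side exceeds $Cm$ in modulus with probability at most $\mathsf e(m)$.

Put $Y=M_1^R+B_{6m}+M_2^L$ and $V=V_1^R+V_2^L$. Then
$$Ee^{z\zeta_1}=e^{z^2EV/2}\,E\exp\Big(z\big[Y+\tfrac z2(V-EV)\big]\Big).$$
For each fixed $|z|\le1$, Step 4 shows that the bracket is centred and regular on $(3m,9m]$, with uniform constants. Lemma 6 gives
$$0<|Ee^{z\zeta_1}|\le e^{Cm|z|^2}\qquad(|z|\le cm^{\gamma-1}).$$

It remains to identify the variance. The variables $T_k$ and $T_k'$ have the same conditional mean. Their conditional variances differ only through cells with a failure. Hence $|ET_k^2-E(T_k')^2|\le k\,\mathsf e(m)$. Divide by $k$, let $k\to\infty$ with $m$ fixed, and use (10):
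$$|E\zeta_1^2-6m\sigma^2|\le\mathsf e(m).$$

Theorem 3, followed by a rescaling of the Gaussians that costs $C/n$ in $L^1$, shows that $(\zeta_i)_{i\le N}$ is $Cm$-close to i.i.d. $N(0,6m\sigma^2)$ variables. Thus $(S_{6mk})_{k\le N}$ is $Cm$-close to $(\sigma W_{6mk})_{k\le N}$.

By (L) and Gaussian tail bounds, both processes oscillate by at most $Cm$ within every cell, outside probability $n\,\mathsf e(m)$. This proves (1).

### 5.3. A single Brownian motion

Let $n_r=2^{2^r}$. The processes $(H(n_r,k])_{n_r<k\le n_{r+1}}$ are independent for different $r$. By (1) and (8), the $r$-th can be coupled with a piece of $\sigma W$ with error $C2^{r/\gamma}$, outside probability $C/n_{r+1}$.

Realise these couplings using independent auxiliary uniform variables. The Brownian pieces are then independent, and they concatenate to a Brownian motion.

By (8) and Borel–Cantelli, almost surely for all large $r$,
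$$\max_{n_r<k\le n_{r+1}}|S_{(n_r,k]}-\sigma(W_k-W_{n_r})|\le C2^{r/\gamma}.$$
For $n_r<k\le n_{r+1}$, the accumulated errors form a geometric sum of size $O(2^{r/\gamma})=O((\log k)^{1/\gamma})$.

### 5.4. The case $\sigma=0$

By (9), $S_k$ is bounded in $L^2$. Leonov's theorem [Le] gives $X_t=U_t-U_{t-1}$, where $U_t$ is a centred, stationary, square integrable function of the innovations.

Write $E_k=E_{(-\infty,k]}$. As $l\to\infty$, both $E_kU_l$ and $(1-E_k)U_{-l}$ tend to $0$ in $L^2$. Hence
$$U_0=\sum_{t\le0}(1-E_k)X_t-\sum_{t\ge1}E_kX_t.$$
By (D) and (L), $\|U_0+E_k\bar S_{(0,2k]}\|_1\le\mathsf e(k)$. So $P(|U_0|>2Ak+1)\le\mathsf e(k)$. Since $S_n=U_n-U_0$, both (1) and the ASIP follow.

### 5.5. Necessity of (L)

Assume (D) and the ASIP. Almost surely $|W_j-W_i|=O(\sqrt{(j-i)\log(j+2)})$, uniformly over integers $0\le i<j$. So for some $K\ge1$, with probability at least $1/2$,
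$$|S_j-S_i|\le K\big(j-i+(\log(j+2))^{1/\gamma}\big)\quad\text{for all }0\le i<j.$$

Let $k\le N$ with $N$ large. The variables
$$\tilde S_l=E_{(3Nl-N,\,3Nl+2N]}S_{(3Nl,\,3Nl+k]},\qquad0\le l<N,$$
are i.i.d., and each is within $\mathsf e(N)$ in $L^1$ of the corresponding sum.

Put $x=K(k+(\log(3N^2+2))^{1/\gamma})$. Then $P(|\tilde S_0|\le x+1)^N\ge1/4$, and so $P(|S_k|>x+2)\le2/N$.

Given a large $y\ge2Kk$, choose $N=\lceil e^{cy^\gamma}\rceil$ with $c$ small. Then $N\ge k$ and $x+2\le y$. This proves (L), and completes the proof of Theorem 1. ∎

## 6. Proof of Corollary 2

### Part (a)

Let $1/\gamma=\max(1,1/\gamma_1+1/\gamma_2)$. Condition (D) is immediate, and so is (L) if $\gamma_2=\infty$. For causal sequences with $\gamma<1$, (L) follows from [XWZY, Theorem 4]. The following argument covers all cases with $\gamma_2<\infty$.

Put $\beta=\gamma_1/\gamma_2$ and $X_{t,\ell}=E_{[t-\ell,t+\ell]}X_t$. For $\ell\ge1$, call the window $[t-\ell,t+\ell]$ *exceptional* if
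$$|X_{t,\ell}|>\ell^\beta\quad\text{or}\quad|X_{t,\ell}-X_{t,\ell-1}|>\ell^{-2}.$$
This event depends only on the window. By Jensen's and Markov's inequalities, its probability is at most $Ce^{-c\ell^{\gamma_1}}$. If $R_t$ is the largest exceptional radius at $t$, or $0$ if there is none, then $|X_t|\le(R_t+1)^\beta+1$.

Among the windows $[t-R_t,t+R_t]$ with $1\le t\le k$ and $R_t\ge1$, greedily select disjoint ones in decreasing order of radius. Call the selected radii $\ell_i$. Every such $t$ lies within $2\ell_i$ of a selected centre with $\ell_i\ge R_t$. Therefore
$$|S_k|\le2k+C\sum_iy_i,\qquad y_i=\ell_i^{1+\beta}.$$

Note that $y_i^\gamma\le\ell_i^{\gamma_1}$. So some $y_i$ exceeds $x$ with probability at most $k\,\mathsf e(x)$. Let $u=c'x^{\gamma-1}$ with $c'$ small. Expand $\prod_i(1+(e^{uy_i}-1))$, and use the independence of disjoint windows:
$$E\big[e^{u\sum y_i};\ \max y_i\le x\big]\le\prod_{t\le k}\ \prod_{\ell^{1+\beta}\le x}\Big(1+Ce^{-c\ell^{\gamma_1}}\big(e^{u\ell^{1+\beta}}-1\big)\Big)\le e^{Cuk}.$$
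For $x\ge2Ck$, Markov's inequality gives $P(\sum y_i>x)\le\mathsf e(x)$. This proves (L).

### Optimality

Suppose $X_0$ is bounded and $\sigma>0$. Over windows of length $\lfloor\delta\log n\rfloor$ in $[0,n]$, the largest increment of $\sigma W$ is asymptotic to $\sigma\sqrt{2\delta}\log n$, by the Erdős–Rényi law. The increments of $S$ are at most $\|X_0\|_\infty\delta\log n$. For small $\delta$ this rules out an error $o(\log n)$. This proves optimality in (b), and in (a) when the exponent is $1$.

Now let $1/\gamma_1+1/\gamma_2>1$ and $\beta=\gamma_1/\gamma_2$. Take $P(\varepsilon_0=\ell)\propto e^{-\ell^{\gamma_1}}$ for integers $\ell\ge0$, and put
$$Y_t=\max\{\varepsilon_{t-u}^\beta:u\ge0,\ \varepsilon_{t-u}>u\},\qquad X_t=Y_t-EY_t,$$
with $\max\emptyset=0$. Union bounds verify the hypotheses of (a). If $\beta=0$, then $EY_t<1$.

By Borel–Cantelli, $\varepsilon_t=\ell_t:=\lfloor(\log t)^{1/\gamma_1}\rfloor$ infinitely often. For such large $t$,
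$$S_{[t,t+\ell_t)}\ge\ell_t(\ell_t^\beta-EY_0)\ge c(\log t)^{1/\gamma_1+1/\gamma_2}.$$
The corresponding Brownian increments are $O(\sqrt{\ell_t\log t})$, which is of smaller order. So $O$ cannot be replaced by $o$.

### Part (b)

We use the representation in [CDKM1, §2.2] and [CDKM2, Theorem 2.4], which rests on [Ko]. It provides the following objects.

- There are i.i.d. letters $\varepsilon_t$ with integer heights $h\ge1$ such that $Ee^{ch^\gamma}<\infty$.
- A stationary chain $g_t=(w,\ell)$, $0\le\ell<h(w)$, increases $\ell$ by one at each step. From the top level it *renews* at $(\varepsilon_{t+1},0)$.
- The observed process has the law of $X_t=\psi((g_{t+u})_u)$ for a bounded $\psi$. If two paths agree on an interval containing $r$ renewals on each side of $0$, their values of $\psi$ differ by at most $Ce^{-cr}$.

Condition (L) holds by boundedness.

Suppose first that the heights have greatest common divisor $1$. Two independent stationary states, driven by the same letters, meet within $k$ steps with probability at least $1-\mathsf e(k)$ [CDKM1, Lemma 2.1]. By subadditivity of $x^\gamma$, the probability of fewer than $r$ renewals in $k$ steps is at most $C^{r+1}e^{-ck^\gamma}$. This is $\mathsf e(k)$ for $r=\lfloor c'k^\gamma\rfloor$ with $c'$ small.

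Resample the chain up to time $-2k$ and the letters after time $2k$. By the two estimates, this changes $X_0$ by $\mathsf e(k)$ in $L^1$. Hence $X_0$ is a function of the letters, (D) holds, and Theorem 1 applies.

If the greatest common divisor is $d>1$, condition on the level of $g_0$ modulo $d$. In phase $0$, $(g_{dt})$ is the aperiodic chain with heights $h/d$. The variables $X_{dt}+\dots+X_{dt+d-1}$ are centred observables of the same kind, so the previous case applies. The other phases are shifts by fewer than $d$ steps, which change the sums by $O(1)$. So the ASIP holds in every phase with the same $\sigma$, and hence unconditionally.

### Part (c)

Let $v_t$ be unit vectors representing the stationary chain on projective space, and put $X_t=\log|\varepsilon_tv_{t-1}|-\lambda$. By [CDM, Proposition 5], the $k$-th increments from any two starting directions differ by at most $\mathsf e(k)$ in $L^1$. This gives (D).

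Also $|X_t|\le y_t:=\log N(\varepsilon_t)+|\lambda|$, and the $y_t$ are i.i.d. For $u=c'x^{\gamma-1}$ we have $E[e^{uy_t};y_t\le x]\le e^{Cu}$. Thus
$$P(|S_k|>x)\le k\,\mathsf e(x)+e^{-u(x-Ck)},$$
which gives (L). Theorem 1 therefore applies to $\log|A_nv_0|-n\lambda$.

Finally, $\inf_n|A_nx|/\|A_n\|>0$ a.s. for every $x\ne0$ [BL, Part A, Chapter III]. So $\log|A_nv_0|$, $\log|A_nx|$ and $\log\|A_n\|$ differ by almost surely bounded amounts. ∎
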